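# Lubotzky's dynamical decomposition conjecture for SL(2,ℝ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For n ≥ 3, almost every representation of the free group F_n into SL(2,ℝ) or PSL(2,ℝ) is primitive stable or redundant. This proves a conjecture of Lubotzky for these groups. We also classify the primitive-stable representations and show that they form the largest domain of discontinuity for Out(F_n). The method extends the almost orbifold coverings of Dutra to non-discrete groups.

## 1. Introduction

Let F be free of rank n ≥ 3, and let G = PSL(2,ℝ) act on the hyperbolic plane ℍ. The group Aut(F) acts on Hom(F,G) = Gⁿ and preserves Haar measure. An element of F is *primitive* if it belongs to a basis. A representation ρ is

- *redundant* if some proper free factor of F has dense image;
- *primitive stable* if an orbit map from the Cayley tree of F to ℍ sends the axes of all primitive elements to quasi-geodesics with uniform constants.

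Write R and PS for these two invariant open sets.

**Conjecture (Lubotzky).** PS ∪ R has full measure.

The conjecture is posed for general semisimple groups. Gelander's survey [Ge2, §3] records it as "still open even for SL(2,ℝ)". See also [Lu] and [Mi, §5].

### Previous results

- Minsky [Mi] proved that Out(F) acts properly discontinuously on PS/G. He showed that PS contains the Schottky representations and the holonomies of finite-area surfaces with one cusp. Hence for even n it contains dense representations.
- Gelander and Minsky [GM] proved that Aut(F) acts ergodically on R.
- Nair [Na] proved that the holonomy of a closed hyperbolic surface with a single cone point, of angle less than π, is primitive stable.
- Almost every dense representation is redundant when the target is a compact connected Lie group [Ge1], or SL₂ over a non-archimedean local field of characteristic not 2 [Gl]. For PSL(2,ℚ_p), every dense representation with torsion-free image is redundant [GL].
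- In rank two, where Out(F) is a mapping class group, the real dynamics was determined by Goldman [Go2].

### New results

Call ρ a *cone representation of angle θ* if n = 2g and ρ is the holonomy of a closed oriented hyperbolic surface S of genus g with a single cone point z of angle θ, under some isomorphism F ≅ π₁(S∖z).

**Theorem A.** Let n ≥ 3. If ρ: F → G is neither primitive stable nor redundant, then some non-trivial element of F has parabolic or finite-order image. Consequently PS ∪ R is open, dense and of full measure.

**Theorem B.** Let n ≥ 3. A representation F → G is primitive stable if and only if it is one of the following:

1. a Schottky representation (discrete, faithful and convex cocompact);
2. the holonomy of a finite-area hyperbolic surface with exactly one cusp;
3. a cone representation of angle θ ∈ (0,2π).

Every other representation is a limit of redundant ones.

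**Corollary C.** Let n ≥ 3.

1. Out(F) acts ergodically on the complement of PS/G in Hom(F,G)/G. The set PS/G is the largest open invariant set on which the action is properly discontinuous.
2. If n is odd, every dense representation under which no primitive element has finite-order image is redundant.
3. Aut(F) acts ergodically on the dense representations if and only if n is odd.

The results pass to SL(2,ℝ). Indeed Hom(F,SL(2,ℝ)) → Hom(F,G) is a finite covering that respects density, redundancy and primitive stability, and [GM] applies to SL(2,ℝ). We make no claim about PSL(2,ℂ).

### Method

Louder [Lo] and Dutra [Du] study a generating tuple of a surface group or a closed 2-orbifold group by minimising a complexity over its Nielsen class. One can simplify as long as a relation has a free edge. When no free edge remains, the complex closes up to a surface that covers the orbifold away from one exceptional disc. For Dutra's special almost orbifold coverings of hyperbolic orbifolds, that disc can be filled by a cone of angle at most 2π.

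Section 3 carries out this scheme with hyperbolic length as the complexity, so that discreteness is not needed. Section 4 proves that the resulting cone representations are primitive stable when θ < 2π. Section 5 treats the limiting angle 2π.

## 2. Preliminaries

Elliptic elements are non-trivial by convention. A subgroup of G is *elementary* if it fixes a point of ℍ ∪ ∂ℍ or preserves a geodesic. A non-elementary subgroup is discrete or dense.

Call ρ *admissible* if no primitive element has elliptic or trivial image. Let Ω(ρ) be the closure of the orbit of ρ under Aut(F) × G, where G acts by conjugation.

**Lemma 2.1.**

(a) A redundant representation sends some primitive element to an elliptic.

(b) If ρ is non-elementary and sends a primitive element to an elliptic of infinite order, then ρ is redundant.

(c) If ρ is non-elementary and admissible, then every σ ∈ Ω(ρ) is admissible.

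*Proof.* (a) Write F = A ∗ ⟨x⟩ with ρ(A) dense. The coset xA consists of primitive elements and has dense image.

(b) Let x₁,…,x_n be a basis with ρ(x₁) an irrational rotation. Some ρ(x_j) moves its centre, and then ρ⟨x₁,x_j⟩ is dense.

(c) Ellipticity is an open condition, so it suffices to exclude σ(x₁) = 1 for a basis x₁,…,x_n. Take ρ_k → σ in the orbit of ρ. Let y be x_j or x_jx_l, where j, l > 1 are distinct.

By (a), ρ_k⟨x₁,y⟩ is not dense. By Jørgensen's inequality [Jø], it is elementary for large k. Its generators are neither elliptic nor trivial, so they share a fixed point in ∂ℍ.

If ρ_k(x₁) is parabolic, it follows that ρ_k is elementary. Suppose it is hyperbolic, fixing 0 and ∞. If ρ_k(x_j) fixed only 0 and ρ_k(x_l) only ∞ among these two points, their product would fix neither. So all the generators share a fixed point, and ρ_k is again elementary. This is a contradiction. ∎

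We also use Whitehead's theory. Given a basis B, the *Whitehead graph* W(u) of a cyclically reduced word u has vertex set B ∪ B⁻¹. It has an edge from x⁻¹ to y for each cyclic occurrence of xy in u.

**(W1)** If u is primitive, W(u) is disconnected or has a cut vertex [Wh].

**(W2)** Let A ⊂ B ∪ B⁻¹ with e ∈ A and e⁻¹ ∉ A. There is an automorphism that changes the cyclic length of every u by the number of edges of W(u) leaving A, minus the degree of e in W(u) [LS, Proposition I.4.16].

## 3. Shortest graphs

A *carrier graph* for σ consists of a finite connected graph X, an isomorphism F ≅ π₁X, and a σ-equivariant piecewise geodesic map f from the universal cover X̃ to ℍ. Its *length* is the sum of the lengths of the images of the edges, one from each F-orbit. Shortest carrier graphs were studied by White [Wt] in hyperbolic 3-manifolds.

The following is the free-edge move of Louder and Dutra in this setting.

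**Lemma 3.1 (exchange).** Suppose that the endpoints of a path in X̃ have the same image under f, and that its projection to X traverses an open subinterval I of an edge exactly once. Then σ has a carrier graph obtained by joining these endpoints by an edge of length zero and deleting I.

*Proof.* Attach the new edge e, and attach a disc along the loop formed by e and the projected path. Both e and I are free faces of this disc. So the complex deformation retracts onto X and also onto (X ∪ e)∖I. Extend f by making it constant on each lift of e. ∎

### 3.1 Good graphs

Suppose that X is trivalent, that its edges map to non-degenerate geodesic segments, and that at each vertex the three directions cut the circle into angles in (0,π). The orientation of ℍ makes X a ribbon graph.

Turning left at every vertex traces out the boundary cycles of this ribbon graph, which we call *faces*. Each oriented edge occurs exactly once among the faces. A face with P edges develops to a polygonal line β: ℝ → ℍ that turns strictly left at each vertex. It satisfies β(s+P) = hβ(s), where h is the holonomy of the face.

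Call the carrier graph *good* if every such β is injective on every closed interval of length P. Having a good carrier graph is an open condition on σ, and it is invariant under Aut(F) × G.

**Lemma 3.2.** An admissible representation with a good carrier graph is discrete and faithful, or is a cone representation of angle θ < 2π.

*Proof.* Fix a face. Since β(s+P) ≠ β(s), we have h ≠ 1, and β avoids any fixed point of h.

Consider the pencil of geodesics orthogonal to the orbits of the one-parameter group through h. Let E be a unit vector field tangent to this pencil, defined away from the fixed point. For 0 < r ≤ P, let ψ_r(s) be the angle at β(s) from E to the segment [β(s),β(s+r)]. This is a continuous family of maps ℝ/Pℤ → ℝ/2πℤ.

The value ψ_P(s) depends only on the orbit that contains β(s). The space of orbits is an interval, so ψ_P has degree zero. Let ψ be the angle from E to the tangent of β, with each corner filled in by its left turn. Letting r → 0 shows that ψ lifts to a periodic real function.

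Along a side, ψ is either a constant in πℤ or avoids πℤ, because the pencil consists of geodesics. At a corner, ψ increases. So if ψ met πℤ, it would pass above that value and never return. Therefore β crosses the pencil transversally, always in the same direction.

If h is not elliptic, β is thus a graph over the pencil and is properly embedded. Its closed left side, modulo ⟨h⟩, is a complete half-open annulus.

Suppose h is elliptic with centre o. Then o lies to the left of every side. Otherwise it would lie to the right of every side, and the distance to o would be strictly convex in arclength and periodic along β. The triangles joining o to the sides of one period therefore glue to a cone of some angle θ. Here θ ≠ 2π because h ≠ 1.

In polar coordinates about o, the curve β is the graph of a θ-periodic function r(φ). The function r(φ+2π) − r(φ) has mean zero, so it vanishes somewhere. If θ > 2π, this is a self-intersection within one period. Hence θ < 2π.

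Now glue these annuli and cones to X along the faces. The result is a complete hyperbolic surface, possibly with cone points. The complement of the cone points retracts to X and has the given holonomy.

If there is no cone point, the representation is discrete and faithful. If there are at least two faces, every face represents a primitive element, so by admissibility there is no cone point. The remaining case is a single face filled by a cone. ∎

### 3.2 Minimisation

**Proposition 3.3.** If ρ is non-elementary and admissible, then some σ ∈ Ω(ρ) has a good carrier graph or is a cone representation of angle 2π.

*Proof.* **Step 1: a minimiser.** Minimise length over all carrier graphs of all members of Ω(ρ). In a minimising sequence we may assume that the edges are geodesic and all valences are at least three. After passing to a subsequence and acting by Aut(F) × G, the marked graph and the image of a base vertex are constant. The generators then have bounded displacement, so a subsequence converges to a minimiser (σ,X,f).

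By Lemma 2.1(c), σ is admissible. An embedded cycle in X represents a primitive element, so it has positive length. Thus the edges of length zero form a forest, which we collapse.

If two directions at a point make an angle less than 2π/3, replacing two short initial segments by a tripod decreases length. Hence every minimiser without zero-length edges satisfies:

(∗) At each point there are either two opposite directions, or three directions at mutual angles 2π/3.

Assume that this graph is not good. Choose a face and s < t ≤ s+P with β(s) = β(t) and t−s minimal. Then β[s,t] bounds an embedded polygon Π. Let α be the corresponding path in X. Subdivide X so that α is an edge path and no edge is a loop.

**Step 2: α bounds a subgraph.** The path α uses each oriented edge at most once. By Lemma 3.1 and minimality, each edge that it uses is used in both directions. In particular α is closed, say at x. Let Y be the subgraph it traverses.

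At a vertex of Y other than x, the set of edges in Y is closed under passing to the next edge in the cyclic order. So Y meets the rest of X only at x.

**Step 3: α has trivial holonomy.** Let x̃ be the initial point of the lift of α, and let h′ be the holonomy of α. It fixes f(x̃).

Let d be the first oriented edge of α. Detach d from x and reconnect it by an edge I of length zero. Start α at the new initial point of d. It then crosses I exactly once, directly after d⁻¹; if d⁻¹ is its last edge, append I.

Apply Lemma 3.1 and collapse the new edge. We obtain another minimiser. At the modified vertex its directions are that of d and the h′-images of the other directions at x̃. By (∗), those other directions determine the direction of d. So h′ fixes that direction, and h′ = 1.

**Step 4: Y = X.** Suppose not. Since Π is embedded and h′ = 1, the last edge of α is not d⁻¹. Thus x is trivalent, two of its edges lie in Y, and the third edge b separates X.

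The boundary of Π turns left at all vertices except f(x̃). A compact polygon has at least three convex vertices, so Π lies on the left of its boundary. The image of b therefore points into Π.

Follow b away from Y, continue to an embedded cycle beyond b, and wind around that cycle forever. By admissibility the developed ray is unbounded, so it meets ∂Π again. Follow the ray from this meeting point back to x̃, and then follow the lift of α to the same point of ∂Π. This path crosses an initial interval of b exactly once. Lemma 3.1 gives a shorter graph, a contradiction.

So Y = X, and α is the only face. Gluing Π to X gives a closed hyperbolic surface. Removing an interior point of Π exhibits σ as a cone representation of angle 2π. ∎

## 4. Cone representations are primitive stable

**Theorem 4.1.** A cone representation ρ of angle θ ∈ (0,2π) is primitive stable.

For θ > π, shortest representatives of curves in S∖z can pass through z, and then they need not develop to geodesics. We control them by a positivity argument on the circle at infinity.

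Throughout this section g ≥ 2, and we use the following notation.

- ε = 2π − θ > 0, Σ = S∖z and Γ = π₁S. The element w ∈ F = π₁Σ is peripheral.
- Ŝ is the universal cover of S. It is a plane with cone points of angle θ.
- U is the metric completion of the universal cover of Σ, and Z is the set of added points. There is a projection U → Ŝ and a developing map D: U → ℍ.
- An *arc* is an isotopy class of essential simple arcs in Σ from z to z. If a lift of an arc α joins ζ and ζ′ in Z, put ℓ(α) = d(Dζ,Dζ′).
- A *triangulation* of S has z as its only vertex.

### 4.1 Primitive elements have embedded lifts

**Lemma 4.2.** For each primitive p ∈ F there is a triangulation Δ such that the chain of triangles in U crossed by the axis of p projects to pairwise distinct triangles of Ŝ.

*Proof.* Call a basis a *surface basis* if w has cyclic length 2n in it. The standard basis is one.

The group Γ is freely indecomposable and w ∈ [F,F]. So in a surface basis each generator occurs in w exactly once with each sign. The presentation complex is a closed orientable surface, possibly with some points identified, and free indecomposability excludes such identifications. Hence W(w) is a circle. By the Dehn–Nielsen–Baer theorem [FM, Theorem 8.8], the rose of the basis embeds in Σ with complement a disc around z. Its preimage in Ŝ is the Cayley graph of Γ.

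*Claim: every embedded cycle in this Cayley graph makes every turn that occurs in W(w).*

The cycle bounds a finite union of faces γQ, where Q is a fixed face and γ ∈ Γ. Fix a corner of Q, and let aQ and bQ be the faces across its two sides. These sides carry different generators, so a and b are linearly independent in H₁(S;ℝ). Choose a homomorphism λ: Γ → ℝ with λ(a) = λ(b) = 1.

Take an enclosed face γQ with λ(γ) maximal. Neither γaQ nor γbQ is enclosed. So the cycle contains both sides of the chosen corner of γQ. This proves the claim.

Choose a surface basis that minimises the cyclic length of p. Suppose that the bi-infinite reduced word p^∞ does not lift injectively to the Cayley graph. Then some subword traces an embedded cycle, and it contains every turn of that cycle except possibly the closing turn. By the claim, W(p) contains a path H through all vertices, obtained from W(w) by deleting one edge.

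By (W1), W(p) has a cut vertex e. Then H∖e has two components A₁ and A₂, and no edge of W(p) joins them. Name them so that e⁻¹ ∈ A₂, and apply (W2) to A₁ ∪ {e}.

This set is an interval of the circle W(w), so the length of w changes by 2 − 2 = 0. The length of p drops by the number of edges from e to A₁, which is positive. This contradicts the choice of basis.

So p^∞ lifts injectively. The arcs dual to the rose cut S into one polygon, and the lifted path visits each copy of this polygon in Ŝ at most once. Triangulate the polygon by diagonals. ∎

### 4.2 Disjoint intervals at infinity

A *spray of multiplicity m* is a locally finite tree in U with two properties. Its leaves are exactly its points in Z. The projection to Ŝ is injective away from the leaves and at most m-to-one on the leaves.

**Lemma 4.3.** Let z₁,…,z_k be the images under D of the leaves of a finite spray of multiplicity m, in cyclic order. There are intervals J₁,…,J_k ⊂ ∂ℍ, with disjoint interiors and in the same cyclic order, such that J_i has visual angle ε/m from z_i.

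*Proof.* This is an inequality of Milnor–Wood type. Fix a nowhere-zero vector field on the plane Ŝ. At a regular point, a local developing map identifies ∂ℍ with the circle of directions. Measure directions by their angle from the vector field, lifted to ℝ.

Move along a path of regular points while keeping the point of ∂ℍ fixed. This transports angles by an increasing homeomorphism of ℝ that commutes with translation by 2π. We obtain a flat ℝ-bundle over the complement of the cone points. It has two properties.

(i) *A small anticlockwise loop about a cone point advances every point by the visual angle ε, as seen from the developed cone point.*

Indeed, the radial direction turns by 2π relative to the vector field, but by θ in the developed picture.

(ii) *Every compact set lies in a disc whose anticlockwise boundary has transport h with h(a) ≤ a + 2π for some a ∈ ℝ.*

Enclose the set in a polygonal disc Q₀ whose boundary avoids the cone points. Take a shortest essential loop in the annulus Ŝ∖int Q₀. It exists, because by cocompactness essential loops of bounded length stay within bounded distance of Q₀. It is simple, since otherwise it has a shorter essential subloop. It avoids the cone points, because θ < 2π.

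This loop is polygonal and bounds a disc containing Q₀. The interior angles of that disc are at most π, since otherwise the loop could be shortened outwards.

Now transport the initial tangent direction around the loop. The tangent direction is preserved by transport along each side, and it turns left at the corners. So the transported direction never overtakes the tangent. The tangent turns by 2π in total relative to the vector field, which proves (ii).

Suppose first that the leaves project to distinct cone points. Let h_i be the transport around the anticlockwise lasso that follows the spray to its i-th leaf. The boundary of a thin neighbourhood of the projected spray has transport h_k∘⋯∘h₁.

The boundary of a large disc from (ii) is freely homotopic to the product of this loop and further anticlockwise lassos. By (i), these further lassos move every point forward. Hence

h_k∘⋯∘h₁(a₀) ≤ a₀ + 2π for some a₀.

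Put a_i = h_i(a_{i−1}). The intervals [a_{i−1},a_i] project to the required intervals, with visual angle ε.

In general, suppose j ≤ m leaves project to one cone point. Over a small punctured disc about that point, the holonomy is translation by ε in a suitable fibre coordinate. Shorten the j branches so that they end at distinct points of the disc. Replace the bundle there by the flat bundle whose transition maps are translations and whose holonomy about each new point is ε/j.

The bundle outside the disc is unchanged, and each new lasso is a rotation by ε/j about the same developed point as before. The preceding argument applies. Finally, shrink the intervals to angle ε/m. ∎

Moving the observer a distance r changes visual measure by a factor of at most e^r. Hence:

(4.1) At most 2πm·e^r/ε leaves of a spray of multiplicity m develop into any ball of radius r.

A *periodic spray for c ∈ F* is a c-invariant spray that consists of a line on which c translates, together with whiskers on both sides of the line that end at leaves.

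**Lemma 4.4.** If c has a periodic spray of multiplicity m, then ρ(c) is hyperbolic. Let c⁻ and c⁺ be its fixed points, and let z_i (i ∈ ℤ) be the developed leaves on one side, in order. Then there are distinct points ξ_i, running monotonically from c⁻ to c⁺ in one component of ∂ℍ∖{c⁻,c⁺}, such that:

z_i lies within distance C of each of the geodesics from ξ_i to c⁻, c⁺, ξ_{i−1} and ξ_{i+1}.

Here C depends only on ε/m. The same holds for the other side of the spray, with the other component.

*Proof.* Apply Lemma 4.3 to an exhaustion by finite sprays and pass to a diagonal subsequence. This gives cyclically ordered intervals with disjoint interiors for all the leaves.

By (4.1), the z_i leave every compact set. So ρ(c) is hyperbolic or parabolic, and z_i → c^± as i → ±∞, where possibly c⁺ = c⁻.

The diameters of the J_i tend to zero, while their visual angles from the z_i are constant. So J_i → c^± as well. The same holds on the other side. By the cyclic order, one interval from each side together separate c⁺ from c⁻. Thus ρ(c) is hyperbolic.

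Let ξ_i be the midpoint of J_i as seen from z_i. From z_i, each listed geodesic subtends an angle of at least ε/2m. This bounds its distance from z_i. ∎

In particular, **every essential non-peripheral simple closed curve c in Σ has hyperbolic image**. Such a curve lifts to an essential embedded circle in the annulus Ŝ/⟨c⟩. Joining that circle to one cone point on each side gives a periodic spray.

### 4.3 There are finitely many short arcs

**Lemma 4.5.** For each L, only finitely many arcs satisfy ℓ(α) ≤ L.

*Proof.* Realise all arcs as geodesics in an auxiliary complete finite-area hyperbolic metric on Σ. Fix a cone point ẑ ∈ Ŝ. An oriented arc α is a non-trivial simple loop in S. So the path ααα⋯ lifts to a properly embedded ray from ẑ. We show that these rays meet only at ẑ, even when the arcs cross in Σ.

First let α and β be distinct disjoint arcs. No component of S∖(α ∪ β) is a disc. Such a disc would be a monogon, a bigon, a self-folded triangle, or a square that closes up to a torus, and none of these can occur. Hence α ∪ β is π₁-injective, and the corresponding rays meet only at ẑ. The same holds for the two orientations of one arc.

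Next, use the upper half-plane model for the auxiliary metric, with a point of Z above ẑ at ∞. The lifts of oriented arcs that start at ∞ are vertical lines, ordered from left to right. We claim that any two of them, α < β, are joined by a chain

α = α₀ < α₁ < ⋯ < α_k = β

in which consecutive terms do not cross in Σ.

This is the usual surgery of arcs; compare [Ha]. If α and β cross in Σ, follow β down to its first crossing with a lift of α. That lift is a semicircle which does not cross the vertical line α. So the vertical line γ at its left endpoint satisfies α ≤ γ < β. The projection of γ is isotopic to an initial part of β followed by a part of α. It is simple, does not cross α, and crosses β fewer times than α does. In particular γ ≠ α, and the claim follows by induction on the number of crossings.

Each vertical line determines a lift of its ray to the universal cover of the annulus Ŝ∖ẑ. Each lifted ray separates this cover. For consecutive terms of a chain the lifted rays are disjoint, and they lie in the given order. By transitivity all the lifted rays are pairwise disjoint. The family is invariant under deck transformations, so the rays in Ŝ meet only at ẑ.

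Any finite set of oriented arcs therefore lifts to an embedded star at ẑ. Pushing the centre slightly off ẑ and lifting to U gives a spray of multiplicity one. Now apply (4.1). ∎

### 4.4 Uniform metrics for all triangulations

The next lemma adapts the area argument for Thurston's pleated surfaces.

**Lemma 4.6.** There is K = K(ρ) with the following property. For every triangulation Δ there are a hyperbolic cone metric S_Δ on S, with corresponding metric U_Δ on U, and a ρ-equivariant 1-Lipschitz map D_Δ: U_Δ → ℍ, such that:

(a) D_Δ = D on Z. It maps each edge of Δ monotonically onto a geodesic segment, and decreases distances along that edge by at most 2.

(b) There is a K-bi-Lipschitz homeomorphism S → S_Δ that is isotopic to the identity relative to z.

*Proof.* **Construction.** Use the hyperboloid model, and enlarge ℝ^{2,1} by orthonormal spacelike vectors e_ζ for ζ ∈ Z, permuted by F. The points

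v(ζ) = √2·Dζ + e_ζ

lie in the enlarged hyperbolic space. They are linearly independent, and they lie within distance 1 of ℍ.

Give each triangle of Δ the shape of the non-degenerate triangle spanned by the corresponding points v(ζ). Let D_Δ be orthogonal projection to ℍ. By convexity it moves points of these triangles by at most 1, so (a) holds.

For ζ ≠ ζ′ we have cosh d(v(ζ),v(ζ′)) = 2 cosh d(Dζ,Dζ′). So every arc has length greater than 1 in S_Δ. There are 4g−2 triangles, so the area of S_Δ is less than (4g−2)π.

The cone angle of S_Δ has a positive lower bound independent of Δ. To see this, let w fix ζ, let ζζ′ be an edge, and put s = sinh² d(Dζ,Dζ′). The cone angle is at least the angle φ at v(ζ) between v(ζ′) and v(wζ′). The law of cosines gives

cos φ = (2 + 2s(1+cos θ))/(3+4s) ≤ max{2/3, (1+cos θ)/2} < 1.

The space U_Δ is CAT(−1), since it is simply connected and its vertex links are lines [BH, Chapter II.5]. Hence there is δ₁ ∈ (0,1), independent of Δ, such that a peripheral simple loop through a point at distance at least 2 from z has length greater than δ₁.

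**A diameter bound.** Let γ be a unit-speed minimising geodesic from z in S_Δ. For each δ ∈ (0,1), the area bound gives a number T(δ) with the following property. If r ≥ 2 and γ has length at least r + T(δ), then the δ/2-balls centred on γ[r, r+T(δ)] cannot all be embedded discs. So there is a simple geodesic loop c of length at most δ, based at some γ(r′) in this interval.

By Gauss–Bonnet, c is essential in Σ. If δ ≤ δ₁, it is non-peripheral. Follow γ from z to c, go around c, and return. This gives an arc α with ℓ(α) ≤ 2r′+1. The curve c *borders* α, meaning that it is isotopic to a boundary component of a neighbourhood of α ∪ z.

Put r₁ = 2 and define recursively r_{j+1} = r_j + T(δ_j) + 2. Choose δ_{j+1} ∈ (0,δ_j) smaller than the ρ-translation length of every curve that borders an arc with ℓ ≤ 2r_{j+1}. There are finitely many such curves by Lemma 4.5, and all have hyperbolic image by §4.2. These constants do not depend on Δ.

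If γ had length at least r_{3g}, we would obtain disjoint loops c₁,…,c_{3g−1} with c_j of length at most δ_j. The length of a loop is at least its ρ-translation length, so these loops would be pairwise non-isotopic. But Σ contains at most 3g−2 disjoint, pairwise non-isotopic, essential non-peripheral curves. So every point of S_Δ lies within distance r_{3g} of z.

**Compactness.** Take a Delaunay triangulation of S_Δ with vertex z; see [GGLSW, §3]. Its triangles have circumradius at most r_{3g} and sides of length at least 1. They therefore range over a compact family of non-degenerate shapes.

Its edges are arcs with ℓ ≤ 2r_{3g}. By Lemma 4.5, only finitely many isotopy classes of Delaunay triangulations occur as Δ varies. These two facts give (b). ∎

### 4.5 Proof of Theorem 4.1

Constants denoted C may change from line to line, but do not depend on p.

Fix the standard surface basis, piecewise geodesic arcs in S dual to it, and a point o ∈ ℍ. Let p be primitive. Let g_k be the consecutive vertices of its axis in the Cayley tree, and put o_k = ρ(g_k)o. We must prove

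(4.2) |k − l| ≤ C·d(o_k,o_l) + C.

Let b_k ⊂ U be the lifted dual arc between g_k and g_{k+1}, including its endpoints. Each b_k separates U, with the earlier arcs on one side and the later arcs on the other.

If b_k and b_l share an endpoint, so do all the arcs between them, and the corresponding subword of p^∞ is a subword of w^{±∞}. By (W1), such a subword has at most 2n letters. Disjoint lifted arcs are a definite distance apart. Therefore

(4.3) |k − l| ≤ C·d(b_k,b_l) + C.

Choose Δ as in Lemma 4.2. Transport the b_k to U_Δ by the equivariant lift of the homeomorphism in Lemma 4.6(b), which fixes Z. They still have bounded length and satisfy (4.3). Their endpoints develop near o_k, so D_Δ(b_k) lies within distance C of o_k.

The chain of Δ-triangles crossed by the axis of p is bounded by two p-invariant edge paths Λ and Λ′. Both are bi-infinite, because p is not peripheral. Take the dual line through the chain, and add one whisker to each vertex of Λ and Λ′.

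By Lemma 4.2 this is a periodic spray. Its multiplicity is at most 12g−6, the number of corners at a cone point. Apply Lemma 4.4. Let A be the axis of ρ(p), and let t be the signed coordinate of orthogonal projection to A. Write z_i for the developed vertices of Λ, and ξ_i for the associated points at infinity.

**(1) Each o_k lies within distance C of A.** All the z_i lie within distance C of one half-plane bounded by A. By convexity, so does D_Δ(Λ). Likewise D_Δ(Λ′) lies within distance C of the other half-plane. Both paths pass from one side of b_k to the other, so both meet b_k. Thus o_k is near both half-planes.

**(2) If k ≤ l, then t(o_k) ≤ t(o_l) + C.** The point z_i is near the geodesics from ξ_i to both ends of A, so |t(z_i) − t(ξ_i)| ≤ C. The numbers t(ξ_i) increase, and t is monotone on each geodesic segment. Hence t∘D_Δ is non-decreasing along Λ up to an additive constant.

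Let y_k be the first point of Λ on b_k. By separation, the y_k occur along Λ in non-decreasing order. Since D_Δ(y_k) is near o_k, the assertion follows.

**(3) Each unit ball contains o_k for at most C indices k.** Suppose o_k lies in the ball, and y_k lies on the i-th edge of Λ. The segment [z_i,z_{i+1}] lies within distance C of the geodesic (ξ_i,ξ_{i+1}). So this geodesic passes within distance C of the ball.

These geodesics bound pairwise disjoint half-planes, so only boundedly many indices i occur. For a fixed i, Lemma 4.6(a) bounds the distance between the points y_k that occur. Then (4.3) bounds their number.

By (1) and (2), all of o_k,…,o_l lie in the C-neighbourhood of a segment of A of length at most d(o_k,o_l) + C. Cover that neighbourhood by unit balls and apply (3). This proves (4.2). The opposite inequality is the triangle inequality. ∎

## 5. Near a closed surface group

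Let σ be a cone representation of angle 2π, so that Γ = σ(F) is a cocompact Fuchsian group. Let w be the anticlockwise peripheral element. For τ near σ, write τ(w) = exp ω(τ) with ω(τ) ∈ 𝔰𝔩₂(ℝ) small. Since Γ has trivial centraliser, ω is a submersion near σ [Go1].

Fix a norm on 𝔰𝔩₂(ℝ), and write ⟨·,·⟩ for the Killing form. The set where ⟨Y,Y⟩ < 0 has two components. Let 𝒞 be the one that consists of infinitesimal clockwise rotations.

**Proposition 5.1.** For all τ sufficiently close to σ:

(i) if ω(τ) ∈ 𝒞, then τ is a cone representation of angle less than 2π;

(ii) if ω(τ) ∉ cl 𝒞, then τ sends some primitive element to an elliptic.

*Proof.* Suppose that τ_k → σ all violate (i), or all violate (ii). Put δ_k = |ω(τ_k)| > 0, and assume that ω(τ_k)/δ_k → Y.

**Step 1: normalisation.** For γ ∈ Γ, pushing the puncture gives an automorphism P_γ of F. It induces the identity on Γ and conjugates w by an element that represents γ. The smooth map τ ↦ τP_γ fixes ω⁻¹(0) pointwise. Therefore

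(5.1) dist(τP_γ, τ) = O(|ω(τ)|) and ω(τP_γ) = Ad(γ_τ)ω(τ),

where γ_τ → γ as τ → σ.

By Hedlund's theorem [He], the Γ-orbit of every non-zero null vector is dense in its half of the null cone. By compactness, there are a neighbourhood of the set of null directions and a finite subset of Γ with the following property. Whenever τ is near σ and the direction of ω(τ) is in that neighbourhood, one of the corresponding P_γ at least halves |ω(τ)|.

If ω(τ_k) is not null, apply such moves until its direction leaves the neighbourhood. The process stops, because ⟨ω,ω⟩ ≠ 0 is preserved. By (5.1), the total displacement is bounded by a geometric series with sum O(δ_k). The hypotheses and conclusions of (i) and (ii) are unaffected, and the new limit Y is not null.

If instead the ω(τ_k) are null, we are in case (ii) and Y is a unit vector in −∂𝒞.

So we may assume that Y ∈ 𝒞 in case (i), and that Y ∉ cl 𝒞 in case (ii).

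**Step 2: the case Y ∈ 𝒞.** The fixed points o_k of τ_k(w) converge to a point o ∈ ℍ. Move the puncture by an isotopy of ℍ/Γ, so that its lift ζ fixed by w develops to o. Take a geodesic triangulation of ℍ/Γ with the puncture as its only vertex.

For u ∈ F, move the developed vertex σ(u)o to τ_k(u)o_k. For large k, all triangles remain non-degenerate and positively oriented. They glue to a cone surface with holonomy τ_k and angle θ_k → 2π. Since τ_k(w) is a small clockwise rotation, θ_k < 2π. This proves (i).

**Step 3: elliptic primitive elements.** Choose a standard basis with w = u·aba⁻¹b⁻¹, where u is a word in the remaining generators. Put c = ua, so that bab⁻¹ = w⁻¹c. Neither c nor a involves b, so the following element is primitive:

p_m = c⁻ᵐbaᵐ = (c⁻ᵐw⁻¹cᵐ)⋯(c⁻¹w⁻¹c)·b.

The map Ad σ(c)⁻¹ has eigenvalues λ > 1, 1 and λ⁻¹. Let N and N′ be null eigenvectors for λ and λ⁻¹, with ⟨N,N′⟩ = 1. Let λ_k be the top eigenvalue of Ad τ_k(c)⁻¹. After passing to a subsequence, choose m_k = O(log(1/δ_k)) with

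δ_k(λ_k + ⋯ + λ_k^{m_k}) → s ∈ (0,∞).

The vector Ad τ_k(c)^{−j}ω(τ_k) equals λ_k^j times the top eigencomponent of ω(τ_k), up to an error O(δ_k) that is uniform in j. For j ≤ m_k, the norms of these vectors have bounded sum, and the total error O(m_kδ_k) tends to zero. Hence

τ_k(p_{m_k}) → exp(−s⟨Y,N′⟩N)·σ(b).

Replacing τ_k by τ_kP_γ changes λ_k by O(δ_k), which does not change s. So for each γ ∈ Γ,

(5.2) τ_k(P_γ(p_{m_k})) → exp(−s⟨Y, Ad(γ)⁻¹N′⟩N)·σ(b).

The elements σ(b) and σ(c) do not commute, so they have no common fixed point. After lifting to SL(2,ℝ), the trace of exp(tN)σ(b) is therefore a non-constant affine function of t. So this element is elliptic for t in a non-empty open interval I, and 0 ∉ I because σ(b) is hyperbolic.

Suppose that −⟨Y,ν⟩ has the sign of I for some ν in the half of the null cone that contains N′. By Hedlund's theorem, some γ makes the limit in (5.2) elliptic. Then τ_k sends a primitive element to an elliptic for large k.

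The cone 𝒞 is self-dual. So the set of Y for which this supposition fails is either cl 𝒞 or −cl 𝒞, and it depends only on σ and the basis.

Since ω is a submersion, every unit vector of 𝒞 arises as the limit Y of some sequence. By Step 2 and Theorem 4.1, the terms of such a sequence eventually have no elliptic primitive elements. So the set where the supposition fails is cl 𝒞. This proves (ii). ∎

## 6. Proofs of the main results

**Proposition 6.1.** A non-elementary admissible representation ρ satisfies one of the following:

(a) ρ is discrete and faithful;

(b) ρ is a cone representation of angle less than 2π;

(c) n is even, some non-trivial element has parabolic or trivial image, and ρ is a limit of representations that send a primitive element to an elliptic.

*Proof.* All three conclusions are invariant under Aut(F) × G. So we may assume that ρ is as close as we like to the representation σ of Proposition 3.3.

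If σ has a good carrier graph, so does ρ, and Lemma 3.2 gives (a) or (b).

Otherwise Proposition 5.1 applies, and admissibility forces ω(ρ) ∈ cl 𝒞. If ω(ρ) ∈ 𝒞, then (b) holds. If ω(ρ) ∈ ∂𝒞, then ρ(w) is parabolic or trivial. Since ω is a submersion, arbitrarily small perturbations of ρ have ω ∉ cl 𝒞, which gives (c). ∎

**Proof of Theorem A.** Suppose that no non-trivial element has parabolic or finite-order image. Then ρ is faithful, hence non-elementary. If ρ is not admissible, it is redundant by Lemma 2.1(b).

If ρ is admissible, case (a) or (b) of Proposition 6.1 holds. In case (a), the image is a finitely generated Fuchsian group without parabolics, so ρ is Schottky and primitive stable. In case (b), ρ is primitive stable by Theorem 4.1.

The remaining representations lie in countably many sets of the form {tr²ρ(u) = κ}, with u ≠ 1 and κ ∈ [0,4]. Each is a proper analytic subset of the connected manifold Gⁿ, since it contains no Schottky representation. So their union has measure zero. ∎

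**Proof of Theorem B.** Representations of types 1 and 2 are primitive stable by [Mi, §§3–4]. Those of type 3 are primitive stable by Theorem 4.1. The set PS is open and is disjoint from R by Lemma 2.1(a). So it suffices to show that every other representation lies in cl R.

If some primitive element has non-hyperbolic image, perturb that image to an irrational rotation. Then perturb another basis element so that the representation is non-elementary. By Lemma 2.1(b), ρ ∈ cl R. So assume that all primitive elements have hyperbolic image.

If ρ is elementary, it then fixes a point of ∂ℍ. We may write ρ(x_j) as t ↦ λ_jt + μ_j. Perturb so that log λ₁ / log λ₂ is rational. Some primitive element then has multiplier 1, so its image is not hyperbolic. Hence ρ ∈ cl R.

If ρ is non-elementary, apply Proposition 6.1. Case (c) gives ρ ∈ cl R, and case (b) is type 3. In case (a), a cusp of a surface with at least two ends would give a parabolic primitive element. So the quotient surface either has no cusp, or has a cusp as its only end. These are types 1 and 2. ∎

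**Proof of Corollary C.** (1) By Theorem A, the complement of PS agrees with R up to a null set, and the action on R is ergodic [GM]. By this ergodicity, an open invariant set with a properly discontinuous action cannot meet R/G. It therefore misses the closure of R/G, and lies in PS/G by Theorem B.

(2) A counterexample would be admissible by Lemma 2.1(b). But no case of Proposition 6.1 can hold for a dense representation of odd rank.

(3) For odd n, combine (2) with [GM]. For even n, both PS and R contain non-empty open sets of dense representations [Mi], so the action is not ergodic. ∎
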